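\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\allowdisplaybreaks
\newcommand{\rr}{\mathbb R}
\newcommand{\rn}{{\mathbb R^n}}
\newcommand{\zz}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ls}{\lesssim}
\newcommand{\DD}{\mathscr D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\EE}{\mathbb E}
\newcommand{\va}{{\vec\alpha}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Sparse Domination in Several Parameters and
Fractional Integrals on Product Hardy Spaces Associated with
Ball Quasi-Banach Function Spaces
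\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 42B25; Secondary 42B20, 42B30, 42B35, 46E30.
\endgraf{\it Key words and phrases.} sparse domination, strong maximal
operator, multi-parameter singular integral, fractional integral,
product Hardy space, ball quasi-Banach function space.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small{\bf Abstract}\quad
Let $\rn=\rr^{n_1}\times\cdots\times\rr^{n_d}$ and $r,s\in(1,\infty)$.
We prove that the strong maximal operator and the cancellative
$d$-parameter singular integrals, such as the multiple Hilbert transform,
are dominated by $(r,s)$ sparse forms over rectangles. Barron,
Conde-Alonso, Ou, and Rey had shown that the strong maximal operator has
no such bound when $r=s=1$. For the $d$-parameter fractional integral
$I_\va$ we obtain more, namely a pointwise sparse bound with $L^1$
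averages. Now let $\beta\in(1,\infty)$ and let $X$ be a ball quasi-Banach
function space on which the strong maximal operator satisfies a
vector-valued inequality. We deduce that $I_\va$ maps the product Hardy
space $H_X$ to $H_{X^\beta}$ if and only if
$\ell(R)^\va\le C\|\one_R\|_X^{(\beta-1)/\beta}$ for all rectangles $R$.
Applications are given to two-weight inequalities, product Morrey spaces,
and mixed-norm Lebesgue spaces.}
\end{minipage}
\end{center}

\section{Introduction}

The Hardy--Littlewood--Sobolev theorem for the fractional integral
$I_\alpha$ has been carried over to many scales of function spaces,
usually one scale at a time. The ball quasi-Banach function spaces $X$
and the Hardy spaces $H_X$ of Sawano et al.\ \cite{SHYY} make it possible
to treat these scales together. Under assumptions on the Hardy--Littlewood
maximal operator, Chen et al.\ \cite{CJY} proved that $I_\alpha$ maps
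$H_X$ to $H_{X^\beta}$ exactly when
$|B|^{\alpha/n}\le C\|\one_B\|_X^{(\beta-1)/\beta}$ for all balls $B$. The
obstacle which they single out is that no formula for $\|\cdot\|_X$ is
available. One would therefore like to have estimates for the operators
themselves, in which no norm appears.

In one parameter, sparse domination supplies such estimates. A family
$\cS$ of sets is called \emph{sparse} if there are pairwise disjoint
measurable sets $E_R\subset R$, $R\in\cS$, with $|E_R|\ge|R|/2$. An
operator $T$ has an \emph{$(r,s)$ sparse bound} if, for any bounded and
compactly supported $f$ and $g$, there is a sparse family $\cS$ such that
\begin{equation}\label{sparse}
\int_\rn|T(f)||g|\le C\sum_{R\in\cS}\av f_{r,R}\av g_{s,R}|R|,
\qquad \av f_{r,R}:=\Big(\frac1{|R|}\int_R|f|^r\Big)^{1/r},
\end{equation}
with $C$ independent of $f$ and $g$. The Hardy--Littlewood maximal operator
and the Calder\'on--Zygmund operators have $(1,1)$ sparse bounds over
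cubes; see \cite{Le,LN}, and \cite{CM} for the counterpart for fractional
integrals. Much of the present theory of weighted inequalities rests on
these bounds.

Now let $\rn=\rr^{n_1}\times\cdots\times\rr^{n_d}$, and call a product
$R=R_1\times\cdots\times R_d$ of axis-parallel cubes $R_i\subset\rr^{n_i}$
a \emph{rectangle}. The basic operators here are the strong maximal
operator $\cM(f)(x):=\sup_{R\ni x}\av f_{1,R}$, the product singular
integrals, and the fractional integral
\begin{equation}\label{Ia}
I_\va(f)(x):=\int_\rn f(y)\prod_{i=1}^d|x_i-y_i|^{\alpha_i-n_i}\,dy,
\qquad \va\in\prod_{i=1}^d(0,n_i).
\end{equation}
Maximal dyadic rectangles overlap, so the stopping time arguments of the
one-parameter theory break down. Indeed, Barron et al.\ \cite{BCOR} proved
that the strong maximal operator in the plane has no $(1,1)$ sparse bound
over rectangles. Barron and Pipher \cite{BP} found a substitute for
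bi-parameter singular integrals, in which square functions of $f$ and $g$
take the place of $f$ and $g$. To the best of our knowledge, it has
remained open whether \eqref{sparse} holds over rectangles for $r,s>1$.
Two-weight inequalities for $I_\va$ have been proved by other methods; see
Sawyer and Wang \cite{SW}, Sun and Wang \cite{SuW}, and their references.

In this article, we answer this question affirmatively for every $d$. The
strong maximal operator and all cancellative product singular integrals
satisfy \eqref{sparse} over rectangles for \emph{all} $r,s\in(1,\infty)$
(Theorems \ref{thm-M} and \ref{thm-T}). For operators of positive order the
obstruction of \cite{BCOR} disappears: $|I_\va(f)|$ is pointwise dominated
by a bounded number of sums
$$\sum_{R\in\cS}\ell(R)^\va\av f_{1,R}\one_R,\qquad
\ell(R)^\va:=\prod_{i=1}^d\ell(R_i)^{\alpha_i},$$
over sparse families of rectangles (Theorem \ref{thm-I}). From this we
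obtain the $d$-parameter form of the criterion of \cite{CJY} (Theorem
\ref{thm-H}). It involves only single rectangles, although the atoms of
product Hardy spaces are supported in arbitrary open sets.

Two ideas replace the stopping times. At order zero, we attach to each
dyadic rectangle $Q$ the energy $\|\Delta_Q\one_E\|_2^2$ of the martingale
difference of a level set $E$ of $f$. We then prove a weighted inequality
between the strong maximal function and the martingale differences
(Theorem \ref{thm-key}) and use it twice. It shows that these energies
dominate $\cM(\one_E)$, and also that they satisfy a Carleson packing
condition, each time with an arbitrarily small loss of exponent. At positive
order, we select the rectangles whose averages exceed those of all their
ancestors by a small power of the ratio of volumes. Two such rectangles of
very different shapes can be compared through the smallest dyadic rectangle
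containing both, and this forces sparseness.

The article is arranged as follows. Section \ref{s2} contains definitions
and three lemmas of known type. Section \ref{s3} treats the strong maximal
operator and singular integrals. Section \ref{s4} treats $I_\va$ and
product Hardy spaces. In Section \ref{s5}, we apply the results to weighted
ball Banach function spaces, product Morrey spaces, and mixed-norm Lebesgue
spaces.

We close with notation. We write $A\ls B$ if $A\le CB$, where $C$ depends
only on the dimensions, the exponents, and the given space or operator, and
$A\sim B$ if $A\ls B\ls A$. The side length of a cube $P$ is $\ell(P)$, the
mean value of $f$ on $R$ is $\av f_R$, and
$\cM^{(q)}(f):=[\cM(|f|^q)]^{1/q}$. The norm and the inner product of
$L^2(\rn)$ are $\|\cdot\|_2$ and $(\cdot,\cdot)$. The union of the members
of a family $\cF$ is $\bigcup\cF$. We agree that $0/0:=0$.

\section{Preliminaries}\label{s2}

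We begin with the function spaces of \cite{SHYY}.

\begin{definition}
A quasi-normed space $X$ of measurable functions on $\rn$ is a \emph{ball
quasi-Banach function space} if it contains the characteristic functions of
all balls, if $|g|\le|f|$ almost everywhere implies $\|g\|_X\le\|f\|_X$, and
if $0\le f_m\uparrow f$ almost everywhere implies
$\|f_m\|_X\uparrow\|f\|_X$. It is a \emph{ball Banach function space} if,
in addition, it is normed and embeds continuously into
$L^1_{\rm loc}(\rn)$. For $p\in(0,\infty)$, the space $X^p$ is given by
$\|f\|_{X^p}:=\||f|^p\|_X^{1/p}$. The \emph{associate space} $X'$ is given
by $\|g\|_{X'}:=\sup\{\int|fg|:\ \|f\|_X\le1\}$.
\end{definition}

Every ball Banach function space satisfies $X''=X$ with equal norms. In
Section \ref{s4} we use the vector-valued assumption of \cite{CJY}, stated
for the strong maximal operator.

\begin{assumption}\label{ass}
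The space $X$ is a ball quasi-Banach function space, and there is a
$p_-\in(0,\infty)$ such that, for any $p\in(0,p_-)$, $u\in(1,\infty)$, and
measurable functions $f_j$,
$$\Big\|\Big\{\sum_j[\cM(f_j)]^u\Big\}^{1/u}\Big\|_{X^{1/p}}
\ls\Big\|\Big(\sum_j|f_j|^u\Big)^{1/u}\Big\|_{X^{1/p}}.$$
\end{assumption}

If $X$ satisfies this assumption, then so does $X^\beta$, with $\beta p_-$
in place of $p_-$. We also use freely that $\cM$ is bounded on $L^p(\rn)$
for $p\in(1,\infty]$.

A \emph{dyadic grid} in $\rr^{n_i}$ is a nested sequence of partitions into
half-open cubes of side lengths $\rho2^k$, $k\in\zz$, for some $\rho>0$. Fix
one grid in each factor and let $\DD$ be the resulting family of
\emph{dyadic rectangles}. No constant below depends on this choice. By the
one-third trick (see, for instance, \cite{LN}), there are $3^n$ such
families with the following property: each rectangle $R$ lies in a member
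$Q$ of one of them with $\ell(Q_i)\le6\ell(R_i)$ for all $i$.

For a dyadic cube $Q_i\subset\rr^{n_i}$, let
$$\EE_{Q_i}f:=\frac{\one_{Q_i}(x_i)}{|Q_i|}\int_{Q_i}f\,dx_i
\quad\text{and}\quad
\Delta_{Q_i}:=\sum_{P\text{ a child of }Q_i}\EE_P-\EE_{Q_i}.$$
For $S\subset\{1,\ldots,d\}$, we write $Q_S$, $\EE_{Q_S}$, and
$\Delta_{Q_S}$ for the products over $i\in S$, an empty product of operators
being the identity. We omit $S$ when $S=\{1,\ldots,d\}$. The $\Delta_Q$,
$Q\in\DD$, are mutually orthogonal projections whose sum is the identity of
$L^2(\rn)$. For $Q,R\in\DD$,
\begin{equation}\label{anc}
\Delta_Q\one_R=0\ \text{ and }\ \av{\Delta_Qf}_R=0\quad\text{unless }R\subset Q.
\end{equation}

We prove the next three lemmas for completeness. The first uses the
selection procedure of C\'ordoba and Fefferman \cite{CF}.

\begin{lemma}\label{lem-CF}
{\rm(i)} If $\cS\subset\DD$ is sparse and $p\in[1,\infty)$, then
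$\int(\sum_{R\in\cS}\one_R)^p\ls|\bigcup\cS|$.

{\rm(ii)} If $\cF\subset\DD$ is finite and $a_R\ge0$ for $R\in\cF$, then
there is a sparse $\cS\subset\cF$ such that
$\int\max_{R\in\cF}a_R\one_R\ls\sum_{R\in\cS}a_R|R|$.
\end{lemma}

\begin{proof}
Item (i) follows by duality from
$\sum_{R\in\cS}\int_R|g|\le2\int_{\bigcup\cS}\cM(g)$. For (ii), go through
$\cF$ in order of decreasing $a_R$, and put a rectangle into $\cS$ if those
already chosen cover at most half of it. Then $\cS$ is sparse. Let $U_t$ be
the union of the $R\in\cS$ with $a_R>t$. The set
$\{\max_{R\in\cF}a_R\one_R>t\}$ lies in $\{\cM(\one_{U_t})\ge1/2\}$, whose
measure is $\ls|U_t|$. Integration in $t$ gives (ii).
\end{proof}

The second lemma is the dyadic Solyanik estimate; see \cite{HP}.

\begin{lemma}\label{lem-Sol}
Let $\delta>0$, $\cF\subset\DD$, and $U:=\bigcup\cF$. If
$\av{\one_E}_R\le\delta$ for all $R\in\cF$, then
$|E\cap U|\le2d\delta^{1/d}|U|$.
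\end{lemma}

\begin{proof}
We may assume that $\tau:=2\delta^{1/d}<1$ and $|U|<\infty$. Let $M_i$ be
the dyadic maximal operator in $x_i$. Put $V_0:=U\setminus E$ and
$V_i:=\{M_i(\one_{V_{i-1}})>1-\tau\}$, so that
$(1-\tau)|V_i|\le|V_{i-1}|$. Suppose that some $R\in\cF$ has a point outside
$V_d$. Averaging successively in $x_d,\ldots,x_1$, we find that
$|R\cap E|=|R\setminus V_0|\ge\tau^d|R|>\delta|R|$, which is impossible.
Hence $U\subset V_d$ and
$|U\setminus E|\ge(1-\tau)^d|U|\ge(1-d\tau)|U|$.
\end{proof}

The third lemma is the dual form of a weighted square function inequality
of Chang--Wilson--Wolff type \cite{CWW}; see \cite{Wi} for two parameters.
Its proof by convexity is in the spirit of \cite{NRTV}.

\begin{lemma}\label{lem-Q}
Let $\theta\in(0,1)$, $\phi\in L^2(\rn)$, and
$0\le\psi\in L^1_{\rm loc}(\rn)$. Then
$$\sum_{Q\in\DD}\frac{\|\Delta_Q\phi\|_2^2}{\av\psi_Q^\theta}
\ls\int_\rn\frac{|\phi|^2}{\psi^\theta}.$$
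\end{lemma}

\begin{proof}
We may assume that $\phi$ is real and, by monotone convergence, that $\psi$
has a positive lower bound. First let $d=1$ and $B(a,b):=a^2b^{-\theta}$.
The second derivative of $B$ in the direction $(\xi,\zeta)$ equals
$$b^{-\theta}\big[2\xi^2-4\theta\xi z+\theta(1+\theta)z^2\big]
\ge2\,\frac{1-\theta}{1+\theta}\,b^{-\theta}\xi^2,
\qquad z:=\frac{a\zeta}b.$$
Put $B_Q:=B(\av\phi_Q,\av\psi_Q)$. Since $\av\psi_P\le2^n\av\psi_Q$ for each
child $P$ of $Q$, Taylor's formula gives
$$\|\Delta_Q\phi\|_2^2\av\psi_Q^{-\theta}
\ls\sum_{P\text{ a child of }Q}|P|B_P-|Q|B_Q.$$
These differences telescope, and $0\le|P|B_P\le\int_PB(\phi,\psi)$ by
Jensen's inequality. This proves the case $d=1$.

For $d>1$, let $S:=\{2,\ldots,d\}$. For each $Q_S$, apply the case $d=1$ in
$x_1$ to $\Delta_{Q_S}\phi$ and $\EE_{Q_S}\psi$. This bounds the sum by a
multiple of $\sum_{Q_S}\int|\Delta_{Q_S}\phi|^2(\EE_{Q_S}\psi)^{-\theta}$.
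Induction, with $x_1$ fixed, completes the proof.
\end{proof}

Suppose that $|E|<\infty$ and $\av{\one_E}_Q\le\eta$ for all $Q$ in a family
$\cF\subset\DD$. Taking $\phi=\psi=\one_{E\cap\bigcup\cF}$ in Lemma
\ref{lem-Q}, we obtain, for any $\theta\in(0,1)$,
\begin{equation}\label{energy}
\sum_{Q\in\cF}\|\Delta_Q\one_E\|_2^2\ls\eta^\theta\Big|E\cap\bigcup\cF\Big|.
\end{equation}

\section{Strong Maximal Operators and Singular Integrals}\label{s3}

The following theorem is the main result of this article. For $q=1$ it says
that $\cM$ has an $(r,s)$ sparse bound for all $r,s\in(1,\infty)$.

\begin{theorem}\label{thm-M}
Let $1\le q<r<\infty$ and $s\in(1,\infty)$. There is a constant $C$ such
that, for any bounded and compactly supported $f$ and $g$, some sparse
family $\cS$ of rectangles satisfies
$$\int_\rn\cM^{(q)}(f)|g|\le C\sum_{R\in\cS}\av f_{r,R}\av g_{s,R}|R|.$$
\end{theorem}

Its proof rests on the next inequality. For $\theta=0$ this would be the
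weak type $(2,2)$ of the dyadic strong maximal operator. What matters is
that $\theta$ can be arbitrarily close to $1$.

\begin{theorem}\label{thm-key}
Let $\theta\in(0,1)$ and let $h\in L^2(\rn)$ be real-valued. Suppose that a
measurable set $G$ is covered by rectangles $R\in\DD$ with
$|\av h_R|\ge1$. Then
$$|G|\ls\sum_{Q\in\DD}\|\Delta_Qh\|_2^2\,\av{\one_G}_Q^\theta.$$
\end{theorem}

Two lemmas are needed for this theorem.

\begin{lemma}\label{lem-F}
Let $\varepsilon\in(0,1)$, $R\in\DD$, and let $E\subset R$ be measurable.
Then
$$\sum_{Q\in\DD,\,Q\subset R}\frac{\|\Delta_Q\one_E\|_2^2}{\av{\one_E}_Q}
\ls\av{\one_E}_R^{1-\varepsilon}|R|.$$
\end{lemma}

\begin{proof}
Fix $\theta\in(1-\varepsilon/d,1)$. For $\eta\in\{1,1/2,1/4,\ldots\}$,
consider the $Q\subset R$ with $\eta/2<\av{\one_E}_Q\le\eta$. By
\eqref{energy} and Lemma \ref{lem-Sol}, their contribution is
$$\ls\eta^{\theta-1}\min\big\{\av{\one_E}_R,\eta^{1/d}\big\}|R|
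\le\eta^{\theta-1+\varepsilon/d}\av{\one_E}_R^{1-\varepsilon}|R|.$$
The sum over $\eta$ converges.
\end{proof}

The second lemma says the following. If disjoint pieces of $G$ are spread
evenly over rectangles, the martingale differences of the result are still
concentrated where $G$ is dense.

\begin{lemma}\label{lem-Phi}
Let $\theta,\varepsilon,\mu\in(0,1)$, let $G$ be measurable, and let
$\cF\subset\DD$ be finite. Let $G_R\subset G\cap R$, $R\in\cF$, be pairwise
disjoint sets with $|G_R|\ge\mu|R|$, and let $c_R\in[-1,1]$. Then
$\Phi:=\sum_{R\in\cF}c_R\av{\one_{G_R}}_R\one_R$ satisfies
$$\sum_{Q\in\DD}\frac{\|\Delta_Q\Phi\|_2^2}{\av{\one_G}_Q^\theta}
\ls\mu^{-\varepsilon}\sum_{R\in\cF}|G_R|,$$
with a constant independent of $\mu$.
\end{lemma}

\begin{proof}
Put $u_R:=\one_{G_R}$, so that $\Phi=\sum_Rc_R\EE_Ru_R$. On functions which
vanish for $x_i\notin R_i$, the operator $\Delta_{Q_i}\EE_{R_i}$ is zero if
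$Q_i\subset R_i$, and equals $\Delta_{Q_i}$ otherwise. Hence
$$\Delta_Q\EE_Ru_R=\prod_{i=1}^d\big(1-\one_{\{Q_i\subset R_i\}}\big)\Delta_Qu_R.$$
Expanding the product, we obtain
\begin{equation}\label{expand}
\Delta_Q\Phi=\sum_{S\subset\{1,\ldots,d\}}(-1)^{\#S}\Delta_{Q_{S^c}}\phi_{Q_S},
\qquad
\phi_{Q_S}:=\sum_{R\in\cF:\,R_S\supset Q_S}c_R\Delta_{Q_S}u_R.
\end{equation}
It suffices to treat each $S$ separately. For $S=\emptyset$, apply Lemma
\ref{lem-Q} to $\sum_Rc_Ru_R$ and $\one_G$.

Let $S\ne\emptyset$ and fix $Q_S$. Apply Lemma \ref{lem-Q} in the variables
$x_i$, $i\notin S$, with $\psi:=\EE_{Q_S}\one_G$, and integrate in the other
variables. This gives
$$\sum_{Q_{S^c}}\frac{\|\Delta_{Q_{S^c}}\phi_{Q_S}\|_2^2}{\av{\one_G}_Q^\theta}
\ls\int_\rn\frac{|\phi_{Q_S}|^2}{(\EE_{Q_S}\one_G)^\theta}
\le\sum_{R\in\cF:\,R_S\supset Q_S}
\int_\rn\frac{|\Delta_{Q_S}u_R|^2}{\EE_{Q_S}u_R}.$$
The first step is an equality if $S^c=\emptyset$. The second follows from
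the Cauchy--Schwarz inequality and
$\sum_R\EE_{Q_S}u_R\le\EE_{Q_S}\one_G\le1$.

Now sum over $Q_S$. For each $R$, freeze the variables outside $S$ and apply
Lemma \ref{lem-F}, with $\#S$ parameters, to the corresponding slice of
$G_R$. Since $t\mapsto t^{1-\varepsilon}$ is concave, integration over
$R_{S^c}$ yields
$$\sum_{Q_S\subset R_S}\int_\rn\frac{|\Delta_{Q_S}u_R|^2}{\EE_{Q_S}u_R}
\ls\av{u_R}_R^{1-\varepsilon}|R|\le\mu^{-\varepsilon}|G_R|.$$
Summing over $R$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-key}]
Denote the right-hand side by $W$. By monotone convergence, we may assume
that $G$ is covered by a finite family $\cF$ of the given rectangles. Order
$\cF$ greedily: at each step take a rectangle $R$ in which the part of $G$
not yet covered has the largest density, and let $G_R$ be the intersection
of that part with $R$. The sets $G_R$ partition $G$. For
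$\mu\in\{1/2,1/4,\ldots\}$, put
$$\cF_\mu:=\{R\in\cF:\ \mu<\av{\one_{G_R}}_R\le2\mu\}
\quad\text{and}\quad G_\mu:=\bigcup_{R\in\cF_\mu}G_R.$$
All of $G_\mu$ is still uncovered when the first member of $\cF_\mu$ is
chosen. Therefore
\begin{equation}\label{greedy}
\av{\one_{G_\mu}}_R\le2\mu\quad\text{for all }R\in\cF.
\end{equation}

Fix $\mu$ and let $\kappa:=1/(2d)$. Write $h=h'+h''$, where $h'$ is the sum
of the $\Delta_Qh$ with $\av{\one_G}_Q>\mu^\kappa$. Let $\cF'$ consist of
the $R\in\cF_\mu$ with $|\av{h'}_R|\ge1/2$, and let
$\cF'':=\cF_\mu\setminus\cF'$. We have
$|\bigcup\cF'|\ls\|h'\|_2^2\le\mu^{-\kappa}W$. Thus \eqref{greedy} and Lemma
\ref{lem-Sol} give
\begin{equation}\label{part1}
\sum_{R\in\cF'}|G_R|\ls\mu^{1/d-\kappa}W=\mu^\kappa W.
\end{equation}

Next, let $Z:=\sum_{R\in\cF''}|G_R|$, $\sigma:=(1+\theta)/2$, and
$\varepsilon:=\kappa(\sigma-\theta)/2$. Form $\Phi$ as in Lemma
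\ref{lem-Phi} from $\cF''$, with $c_R$ the sign of $\av{h''}_R$. Since
$|\av{h''}_R|\ge1/2$ for $R\in\cF''$, that lemma gives
\begin{align*}
\frac Z2\le(h'',\Phi)
&\le\Big(\sum_{Q:\,\av{\one_G}_Q\le\mu^\kappa}
\|\Delta_Qh\|_2^2\av{\one_G}_Q^\sigma\Big)^{1/2}
\Big(\sum_Q\frac{\|\Delta_Q\Phi\|_2^2}{\av{\one_G}_Q^\sigma}\Big)^{1/2}\\
&\ls(\mu^{2\varepsilon}W)^{1/2}(\mu^{-\varepsilon}Z)^{1/2}.
\end{align*}
Hence $Z\ls\mu^\varepsilon W$. Together with \eqref{part1}, this shows that
$|G_\mu|\ls\mu^\varepsilon W$. Summing over $\mu$ proves the theorem.
\end{proof}

Theorem \ref{thm-M} requires two more lemmas. The first improves the
exponent $1/d$ of Lemma \ref{lem-Sol} to any $\theta<1$, provided that the
ancestors also have small density.

\begin{lemma}\label{lem-up}
Let $\theta\in(0,1)$, $\lambda>0$, $\cF\subset\DD$, and $U:=\bigcup\cF$.
Suppose that $\av{\one_E}_Q\le\lambda$ for every $Q\in\DD$ which contains a
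member of $\cF$. Then $|E\cap U|\ls\lambda^\theta|U|$.
\end{lemma}

\begin{proof}
We may assume that $|U|<\infty$. Let $h$ be the sum of $\Delta_Q\one_U$ over
the $Q$ which contain a member of $\cF$. By \eqref{anc}, $\av h_R=1$ for
$R\in\cF$. Theorem \ref{thm-key} with $G:=E\cap U$ gives
$|G|\ls\lambda^\theta\|h\|_2^2\le\lambda^\theta|U|$.
\end{proof}

The second allows us to sum over the levels of $f$.

\begin{lemma}\label{lem-level}
Let $\eta\in(0,1]$. For $j\in\zz$, let $E_j$ be a measurable set and
$\cF_j\subset\DD$. Suppose that, whenever $R\in\cF_j$, $R\subset Q\in\DD$,
and $l>j$,
$$\av{\one_{E_j}}_R\ge\eta\quad\text{and}\quad\av{\one_{E_l}}_Q\le2^{j-l}.$$
Then $\sum_j|\bigcup\cF_j|\ls\log(2/\eta)\,|U|$, where
$U:=\bigcup_j\bigcup\cF_j$.
\end{lemma}

\begin{proof}
We may assume that there are finitely many rectangles in all. Put
$m_j:=|\bigcup\cF_j|$. By Lemma \ref{lem-CF}, there are sparse families
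$\cS_j\subset\cF_j$ such that $N_j:=\sum_{R\in\cS_j}\one_R$ satisfies
$$\int N_j\sim\int N_j^{3/2}\sim\int N_j^2\sim m_j.$$

Fix $l>j$. Let $\delta:=2^{j-l}$, $\tau:=\delta^{1/(3d)}$, and
$\cQ:=\{Q\in\DD:\ \av{\one_{E_l}}_Q\le\delta\}$. By \eqref{anc} and the
hypothesis, $\Delta_QN_j=0$ unless $Q\in\cQ$. We estimate
$\sum_{Q\in\cQ}\|\Delta_QN_l\|_2^2$.

By Lemma \ref{lem-Q} with $\phi=\psi=N_l$ and $\theta=1/2$, the $Q$ with
$\av{N_l}_Q\le\tau$ contribute $\ls\tau^{1/2}m_l$. Let $V$ be the union of
the remaining $Q\in\cQ$. Since $V\subset\{\cM(N_l)>\tau\}$, we have
$|V|\ls\tau^{-2}m_l$, and Lemma \ref{lem-Sol} gives
$|E_l\cap V|\ls\tau m_l$. For the remaining $Q$, \eqref{anc} shows that
$\Delta_QN_l=\Delta_QN'$, where $N':=\sum_{R\in\cS_l,\,R\subset V}\one_R$.
By Lemma \ref{lem-CF}(i), they contribute at most
$$\|N'\|_2^2\ls\big|\{\cM(\one_{E_l\cap V})\ge\eta\}\big|\ls\eta^{-2}\tau m_l.$$

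Consequently, for all $j$ and $l$,
$$(N_j,N_l)\ls\min\big\{1,\eta^{-1}2^{-|l-j|/(12d)}\big\}(m_jm_l)^{1/2},$$
and hence $\|\sum_jN_j\|_2^2\ls\log(2/\eta)\sum_jm_j$. The lemma now follows
from
$$\sum_jm_j\ls\int_U\sum_jN_j\le|U|^{1/2}\Big\|\sum_jN_j\Big\|_2.\qedhere$$
\end{proof}

In what follows, $\Lambda_{r,s}(f,g)$ denotes the supremum of the sums in
\eqref{sparse} over all finite sparse families of rectangles.

\begin{proof}[Proof of Theorem \ref{thm-M}]
We may assume that $f,g\ge0$. The integral in the theorem is finite, so it
suffices to bound it by a multiple of $\Lambda_{r,s}(f,g)$. By the one-third
trick, we may replace $\cM$ by the maximal operator $\cM_\DD$ over $\DD$.
Put $H:=\sup_{Q\in\DD}\av f_{r,Q}\av g_{s,Q}\one_Q$. Lemma \ref{lem-CF}(ii)
and monotone convergence give $\int H\ls\Lambda_{r,s}(f,g)$.

Fix $p\in(q,r)$, and then $\theta\in(0,1)$ such that
\begin{equation}\label{theta}
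\theta>\max\Big\{\frac1r,\frac1s\Big\}\quad\text{and}\quad
2(1-\theta)<\frac1p-\frac1r.
\end{equation}
Let $E_j:=\{f>2^j\}$ and $F:=\sup_{j\in\zz}2^j[\cM_\DD(\one_{E_j})]^{1/p}$.
If $x\in Q\in\DD$, then $\av{\one_{\{f>t\}}}_Q\le[2F(x)/t]^p$ for all $t>0$.
Since $p>q$, this implies $\av f_{q,Q}\ls F(x)$. It remains to show that
$\int Fg\ls\int H$.

Below, $\lambda$ and $\eta$ range over $\{1,1/2,1/4,\ldots\}$. Let
$A_{j,\lambda}$ be the set on which the supremum defining $F$ is attained at
$j$ and $\lambda/2<\cM_\DD(\one_{E_j})\le\lambda$. These sets cover
$\{F>0\}$ because $f$ is bounded. Let $\cQ_{j,\lambda}$ be the family of the
$Q\in\DD$ which meet $A_{j,\lambda}$. It contains all dyadic ancestors of
its members. For $Q\in\cQ_{j,\lambda}$ and $l>j$,
\begin{equation}\label{dens}
\av{\one_{E_j}}_Q\le\lambda\quad\text{and}\quad
\av{\one_{E_l}}_Q\le2^{(j-l)p}\lambda\le2^{j-l}.
\end{equation}

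Apply Theorem \ref{thm-key} with $h:=2\lambda^{-1}\one_{E_j}$ and
$G:=A_{j,\lambda}\cap\{g>t\}$, and integrate in $t$. Since $\theta s>1$,
Chebyshev's inequality gives
$\int_0^\infty\av{\one_{\{g>t\}}}_Q^\theta\,dt\ls\av g_{s,Q}$. Moreover,
$F\le2^j\lambda^{1/p}$ on $A_{j,\lambda}$. Therefore
\begin{align}\label{main}
\int Fg&\ls\sum_\lambda\lambda^{1/p-2}\sum_j\sum_{Q\in\cQ_{j,\lambda}}
2^j\av g_{s,Q}\|\Delta_Q\one_{E_j}\|_2^2\\
&=\sum_\lambda\sum_{\eta\le\lambda}\lambda^{1/p-2}\int_0^\infty
\sum_j\sum_{Q\in\cF_j}\|\Delta_Q\one_{E_j}\|_2^2\,dt,\nonumber
\end{align}
where
$$\cF_j=\cF_j(\lambda,\eta,t):=\Big\{Q\in\cQ_{j,\lambda}:\
\frac\eta2<\av{\one_{E_j}}_Q\le\eta,\ \ 2^j\av g_{s,Q}>t\Big\}.$$

Fix $\lambda$, $\eta$, and $t$. By \eqref{energy}, Lemma \ref{lem-up}, and
the first inequality in \eqref{dens},
$$\sum_{Q\in\cF_j}\|\Delta_Q\one_{E_j}\|_2^2
\ls\eta^\theta\Big|E_j\cap\bigcup\cF_j\Big|
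\ls(\eta\lambda)^\theta\Big|\bigcup\cF_j\Big|.$$
Each $Q\in\cF_j$ has $\av f_{r,Q}\ge2^j(\eta/2)^{1/r}$, and hence lies in
$\{H>(\eta/2)^{1/r}t\}$. By Lemma \ref{lem-level} and the second inequality
in \eqref{dens},
$$\sum_j\Big|\bigcup\cF_j\Big|\ls\log(2/\eta)\,\big|\{H>(\eta/2)^{1/r}t\}\big|.$$
Inserting these two estimates into \eqref{main}, we obtain
$$\int Fg\ls\sum_\lambda\sum_{\eta\le\lambda}
\lambda^{1/p-2+\theta}\eta^{\theta-1/r}\log(2/\eta)\int H.$$
The double series converges by \eqref{theta}, and the theorem is proved.
\end{proof}

We turn to singular integrals. For $P\in\DD$ and $k\in\{0,1,\ldots\}^d$, let
$P^{(k)}$ be the ancestor of $P$ with side lengths $2^{k_i}\ell(P_i)$.

\begin{definition}\label{def-T}
A \emph{cancellative shift} is an operator
$$f\mapsto\sum_{K\in\DD}\ \sum_{P^{(k)}=Q^{(k')}=K}a_{P,Q}\,(f,h_P)\,h'_Q,
\qquad|a_{P,Q}|\le\frac{(|P||Q|)^{1/2}}{|K|},$$
where $h_P$ and $h'_Q$ are unit vectors in the ranges of $\Delta_P$ and
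$\Delta_Q$. Take the convex hull of all such operators, with arbitrary
$\DD$, $k$, and $k'$, and close it in the weak operator topology of
$L^2(\rn)$. A constant multiple of an element of this closure is called a
\emph{cancellative product singular integral}.
\end{definition}

This class contains the multiple Hilbert transform, by Petermichl \cite{Pe}.
It also contains the paraproduct-free multi-parameter Calder\'on--Zygmund
operators, which the representation theorems of Martikainen \cite{Ma} and Ou
\cite{Ou} express as absolutely convergent series of averages of
cancellative shifts.

\begin{theorem}\label{thm-T}
Every cancellative product singular integral $T$ satisfies \eqref{sparse}
over rectangles for all $r,s\in(1,\infty)$.
\end{theorem}

\begin{proof}
Since $g$ may be multiplied by a unimodular function, it suffices to prove
that $|(Tf,g)|\ls\Lambda_{r,s}(f,g)$ uniformly over all cancellative shifts
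$T$. Fix $q\in(1,\min\{r,s\})$ and put
$$b_K:=\sum_{P^{(k)}=K}\frac{\|\Delta_Pf\|_2^2}{\av f_{q,P}}
\quad\text{and}\quad
b'_K:=\sum_{Q^{(k')}=K}\frac{\|\Delta_Qg\|_2^2}{\av g_{q,Q}}.$$
By the Cauchy--Schwarz and H\"older inequalities,
$$\sum_{P^{(k)}=K}|P|^{1/2}\|\Delta_Pf\|_2\le\big(b_K|K|\av f_{q,K}\big)^{1/2},$$
and likewise for $g$. Thus
$$|(Tf,g)|^2\le\sum_Kb_K\av g_{q,K}\ \sum_Kb'_K\av f_{q,K}.$$
For any measurable set $U$, Lemma \ref{lem-Q} with $\phi:=f\one_U$,
$\psi:=|\phi|^q$, and $\theta:=1/q$ gives
$\sum_{K\subset U}b_K\ls\int_U|f|$. Take $U:=\{\cM^{(q)}(g)>t\}$ and
integrate in $t$. This shows that the first sum is
$\ls\int|f|\cM^{(q)}(g)$. Similarly, the second is
$\ls\int|g|\cM^{(q)}(f)$. Both integrals are $\ls\Lambda_{r,s}(f,g)$ by
Theorem \ref{thm-M}.
\end{proof}

\begin{remark}
By \cite{BCOR}, Theorem \ref{thm-M} is false for $q=r=s=1$ on
$\rr\times\rr$. We do not decide the cases in which exactly one of $r$ and
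$s$ equals $1$. Nor do we treat singular integrals with nonzero paraproduct
parts.
\end{remark}

\section{Fractional Integrals on Product Hardy Spaces $H_X$}\label{s4}

Throughout this section, $\va$ and $I_\va$ are as in \eqref{Ia}. We first
prove the pointwise sparse bound, and then use it to characterize the
boundedness of $I_\va$ from $H_X$ to $H_{X^\beta}$.

\begin{theorem}\label{thm-I}
There are constants $C$ and $m$, depending only on $\va$ and the dimensions,
with the following property. For any $f\in L^1(\rn)$, there are sparse
families $\cS_1,\ldots,\cS_m$ of rectangles such that
$$I_\va(|f|)\le C\sum_{\nu=1}^m\sum_{R\in\cS_\nu}\ell(R)^\va\av f_{1,R}\one_R.$$
\end{theorem}

For $p\in(0,\infty)$, put
$$P_p(f):=\sum_{R\in\DD}\ell(R)^\va\av f_{p,R}\one_R.$$
The theorem will follow from the case $p=1$ of the next lemma.

\begin{lemma}\label{lem-princ}
Let $p\in(0,\infty)$ and $f\in L^p(\rn)$. There is a family
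$\cS\subset\DD$ such that
$$P_p(f)\ls\sum_{R\in\cS}\ell(R)^\va\av f_{p,R}\one_R,$$
and $\cS$ is a union of sparse families whose number is independent of $f$.
\end{lemma}

\begin{proof}
Let $u:=|f|^p$ and choose $\gamma\in(0,1)$ with $\gamma n_i<p\alpha_i$ for
all $i$. Let $\cS$ consist of the $R\in\DD$ such that $\av u_R>0$ and
\begin{equation}\label{princ}
|R|^\gamma\av u_R\ge|Q|^\gamma\av u_Q\quad\text{whenever }R\subset Q\in\DD.
\end{equation}
Suppose that $\av u_R>0$. Since
$|Q|^\gamma\av u_Q\le|Q|^{\gamma-1}\int u$, this quantity attains its
maximum over the dyadic $Q\supset R$ at some $\pi(R)$, and $\pi(R)\in\cS$.
For $Q\in\cS$ and $x\in Q$, summing $d$ geometric series gives
$$\sum_{R\ni x,\ \pi(R)=Q}\ell(R)^\va\av f_{p,R}
\le\av f_{p,Q}\sum_{x\in R\subset Q}\ell(R)^\va
\Big(\frac{|Q|}{|R|}\Big)^{\gamma/p}\ls\ell(Q)^\va\av f_{p,Q}.$$
This proves the pointwise bound.

Now fix $R\in\cS$ and $k\in\zz^d$, and write $|k|:=\sum_i|k_i|$. Let $\cF_k$
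consist of the $R'\in\cS$ which meet $R$, have $\av u_{R'}\ge\av u_R$, and
have $\ell(R_i')=2^{k_i}\ell(R_i)$ for all $i$. These rectangles are
pairwise disjoint. They lie in the ancestor $Q$ of $R$ with side lengths
$2^{\max\{k_i,0\}}\ell(R_i)$, and $|R\cap R'|/|R|=|R'|/|Q|$. Applying
\eqref{princ} to both $R$ and $R'$, we find that
$$\av u_{R'}\ge\big(\av u_R\av u_{R'}\big)^{1/2}
\ge\Big(\frac{|Q|^2}{|R||R'|}\Big)^{\gamma/2}\av u_Q
\ge2^{\gamma|k|/2}\av u_Q.$$
Hence
$$\frac{|R\cap\bigcup\cF_k|}{|R|}=\sum_{R'\in\cF_k}\frac{|R'|}{|Q|}
\le2^{-\gamma|k|/2}.$$

Choose $L\in\mathbb N$ such that
$\sum_{k\in L\zz^d\setminus\{0\}}2^{-\gamma|k|/2}\le1/2$. Split $\cS$ into
$L^d$ classes according to the generations of the $d$ sides modulo $L$.
Obtain $E_R$ from $R$ by removing all $R'\ne R$ of the same class with
$\av u_{R'}\ge\av u_R$. Then $|E_R|\ge|R|/2$, and the sets $E_R$ of one
class are pairwise disjoint.
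\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-I}]
Suppose that $x_i\ne y_i$ for all $i$. By the one-third trick, one of the
$3^n$ dyadic families has a member $R\ni x,y$ with
$\ell(R_i)\sim|x_i-y_i|$ for all $i$. The kernel in \eqref{Ia} is then
$\ls\ell(R)^\va/|R|$. Thus $I_\va(|f|)$ is at most a multiple of the sum of
the $3^n$ functions $P_1(f)$, and Lemma \ref{lem-princ} applies to each.
\end{proof}

We next define product Hardy spaces by a grand maximal function. For
$t\in(0,\infty)^d$, let
$\phi_t(x):=\phi(x_1/t_1,\ldots,x_d/t_d)\prod_it_i^{-n_i}$. Fix
$N\in\mathbb N$ and put
$$\omega(x):=\prod_{i=1}^d(1+|x_i|)^{-N-n_i}\quad\text{and}\quad
p_N(\phi):=\max_\gamma\sup_{x\in\rn}\frac{|\partial^\gamma\phi(x)|}{\omega(x)},$$
where $\partial^\gamma$ runs over the derivatives of order at most $N$ in
each $x_i$.

\begin{definition}
For a tempered distribution $f$, let $\cM_N(f)(x)$ be the supremum of
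$|f*\phi_t(x)|$ over all $t\in(0,\infty)^d$ and all Schwartz functions
$\phi$ with $p_N(\phi)\le1$. The \emph{product Hardy space} $H_X$ consists
of the $f$ for which $\|f\|_{H_X}:=\|\cM_N(f)\|_X$ is finite.
\end{definition}

\begin{theorem}\label{thm-H}
Let $X$ and $p_-$ satisfy Assumption \ref{ass}, let $N>n/p_-$, and let
$\beta\in(1,\infty)$. Then $I_\va$, defined on $H_X\cap C_c^\infty(\rn)$,
extends to a bounded linear operator from $H_X$ to $H_{X^\beta}$ if and only
if there is a constant $C$ such that, for all rectangles $R$,
\begin{equation}\label{test}
\ell(R)^\va\le C\|\one_R\|_X^{\frac{\beta-1}\beta}.
\end{equation}
\end{theorem}

For $d=1$, condition \eqref{test} is that of \cite{CJY}. We again need two
lemmas. The first is a multi-parameter version of the inequality of
Muckenhoupt and Wheeden \cite{MW}.

\begin{lemma}\label{lem-MW}
Let $Y$ satisfy Assumption \ref{ass} and let $p\in(0,\infty)$. Then, for any
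measurable $f$,
$$\|P_p(f)\|_Y\ls\Big\|\sup_{R\in\DD}\ell(R)^\va\av f_{p,R}\one_R\Big\|_Y.$$
\end{lemma}

\begin{proof}
By monotone convergence, we may assume that $f\in L^p(\rn)$. Put
$a_R:=\ell(R)^\va\av f_{p,R}$. By Lemma \ref{lem-princ}, it suffices to
estimate $\sum_{R\in\cS}a_R\one_R$ for a sparse $\cS\subset\DD$. Fix
$u>\max\{1,1/p_-\}$. Since $a_R\one_R\le2^u[\cM(a_R^{1/u}\one_{E_R})]^u$,
the vector-valued inequality on $Y^u$ gives
$$\Big\|\sum_{R\in\cS}a_R\one_R\Big\|_Y
\ls\Big\|\sum_{R\in\cS}a_R\one_{E_R}\Big\|_Y
\le\Big\|\sup_{R\in\DD}a_R\one_R\Big\|_Y.\qedhere$$
\end{proof}

Let $\Gamma(x):=e^{-|x|^2}$. For a suitable $c>0$, the kernel in \eqref{Ia}
equals $\int\Gamma_\tau\,d\nu(\tau)$, where
$d\nu(\tau):=c\prod_i\tau_i^{\alpha_i-1}\,d\tau$ on $(0,\infty)^d$. We shall
use the elementary estimate
\begin{equation}\label{conv}
\omega_a*\omega_b\ls\omega_{a\vee b},\qquad a,b\in(0,\infty)^d,
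\end{equation}
where $a\vee b$ is the coordinatewise maximum. It is the product of $d$
standard one-parameter estimates.

\begin{lemma}\label{lem-point}
Let $p\in(0,\infty)$. For any tempered distribution $f$, Schwartz function
$\phi$, $t\in(0,\infty)^d$, and $x\in\rn$,
$$\int|f*\Gamma_\tau*\phi_t(x)|\,d\nu(\tau)\ls p_N(\phi)\,P_p(\cM_N(f))(x).$$
\end{lemma}

\begin{proof}
Put $\sigma:=\tau\vee t$, $a_i:=\tau_i/\sigma_i$, and $b_i:=t_i/\sigma_i$.
Then $\Gamma_\tau*\phi_t=(\Gamma_a*\phi_b)_\sigma$. Let the derivatives in
$x_i$ fall on $\phi_b$ if $b_i=1$, and on $\Gamma_a$ otherwise, in which
case $a_i=1$. By \eqref{conv}, this gives
$p_N(\Gamma_a*\phi_b)\ls p_N(\phi)$.

Let $R\in\DD$ contain $x$ and satisfy $\ell(R_i)\le\tau_i<2\ell(R_i)$ for
all $i$. Bounded translations change $p_N$ by a bounded factor, and
$\ell(R_i)\le\sigma_i$. Hence
$$|f*\Gamma_\tau*\phi_t(x)|\ls p_N(\phi)\inf_R\cM_N(f)
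\le p_N(\phi)\av{\cM_N(f)}_{p,R}.$$
The set of the $\tau$ which correspond to a given $R$ has $\nu$-measure
$\sim\ell(R)^\va$. Summing over $R\ni x$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-H}]
Fix $p\in(n/N,p_-)$. By Assumption \ref{ass}, $\cM^{(p)}$ is bounded on $X$.

We begin with the sufficiency. Let $\|f\|_{H_X}=1$ and $F:=\cM_N(f)$. For
every rectangle $R$, we have
$\av F_{p,R}\|\one_R\|_X\le\|\cM^{(p)}(F)\|_X\ls1$. Together with
\eqref{test}, this gives $\ell(R)^\va\av F_{p,R}\ls\av F_{p,R}^{1/\beta}$.
By Lemma \ref{lem-MW} with $Y:=X^\beta$,
$$\|P_p(F)\|_{X^\beta}\ls\big\|[\cM^{(p)}(F)]^{1/\beta}\big\|_{X^\beta}\ls1.$$
In particular, $P_p(F)$ is finite at some point. Lemma \ref{lem-point} at
that point shows that
$$\phi\mapsto\int f(\Gamma_\tau*\phi)\,d\nu(\tau)$$
is a tempered distribution, which we call $I_\va(f)$. It depends linearly on
$f$, and agrees with \eqref{Ia} for $f\in C_c^\infty(\rn)$ by Fubini's
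theorem. Lemma \ref{lem-point} also gives $\cM_N(I_\va(f))\ls P_p(F)$. Hence
$\|I_\va(f)\|_{H_{X^\beta}}\ls1$.

For the necessity, let $\psi:=\partial^\gamma\chi$, where
$0\ne\chi\in C_c^\infty(\rn)$ and $\partial^\gamma$ has order exactly $N$ in
each $x_i$. Let $p_N(\phi)\le1$. In $\psi*\phi_t$, move the derivatives in
$x_i$ onto $\phi_t$ for those $i$ with $t_i\ge1$. By \eqref{conv},
$$|\psi*\phi_t|\ls\Big(\prod_{i:\,t_i\ge1}t_i^{-N}\Big)\,\omega*\omega_t\ls\omega.$$
Since $N>n/p$, it follows that $\cM_N(\psi)\ls\cM^{(p)}(\one_{[0,1)^n})$.
On the other hand, the Fourier transform shows that $I_\va(\psi)\ne0$. Thus
$\cM_N(I_\va(\psi))$ has a positive lower bound on $[0,1)^n$.

Given a rectangle $R$, transplant $\psi$ by the coordinatewise dilation and
translation which carry $[0,1)^n$ onto $R$, and call the result $\psi^R$.
Then $\cM_N(\psi^R)\ls\cM^{(p)}(\one_R)$ and
$\ell(R)^\va\one_R\ls\cM_N(I_\va(\psi^R))$. Therefore
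$$\ell(R)^\va\|\one_R\|_X^{1/\beta}\ls\|I_\va(\psi^R)\|_{H_{X^\beta}}
\ls\|\psi^R\|_{H_X}\ls\|\one_R\|_X,$$
which is \eqref{test}.
\end{proof}

\section{Applications}\label{s5}

We apply the preceding results to three classes of spaces. The Hardy spaces
below are defined with $N$ as in Theorem \ref{thm-H}.

\subsection{Weighted Ball Banach Function Spaces}

Sparse bounds yield two-weight inequalities in which neither weight has to
satisfy a doubling or a Muckenhoupt condition.

\begin{theorem}\label{thm-w}
Let $X$ be a ball Banach function space and let $p,q\in(1,\infty)$. Assume
that $\cM^{(p)}$ is bounded on $X$ and $\cM^{(q)}$ is bounded on $X'$. Let
$T:=I_\va$, or let $T$ be $\cM$ or a cancellative product singular integral
and put $\va:=0$. Let $u$ and $v$ be positive measurable functions such that
$$\sup_R\ell(R)^\va\av u_{a,R}\av{v^{-1}}_{b,R}<\infty$$
for some finite $a>q/(q-1)$ and $b>p/(p-1)$, where $R$ runs over all
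rectangles. Then $\|uT(f)\|_X\ls\|vf\|_X$ for all bounded and compactly
supported $f$.
\end{theorem}

\begin{proof}
Define $r,s\in(1,\infty)$ by $1/r:=1/p+1/b$ and $1/s:=1/q+1/a$. Let
$g\in X'$ be such that $ug$ is bounded and compactly supported. For any
sparse family $\cS$ of rectangles, H\"older's inequality gives
\begin{align*}
\sum_{R\in\cS}\ell(R)^\va\av f_{r,R}\av{ug}_{s,R}|R|
&\ls\sum_{R\in\cS}\av{vf}_{p,R}\av g_{q,R}|E_R|\\
&\le\int_\rn\cM^{(p)}(vf)\,\cM^{(q)}(g)\ls\|vf\|_X\|g\|_{X'}.
\end{align*}
By Theorem \ref{thm-M}, \ref{thm-T}, or \ref{thm-I}, the same bound holds
for $\int|uT(f)g|$. Monotone convergence and $X''=X$ complete the proof.
\end{proof}

\begin{remark}
For $X=L^t(\rn)$ with $t\in(1,\infty)$, any $a>t$ and $b>t/(t-1)$ are
admissible. This is the power bump condition, studied for the one-parameter
maximal operator by Neugebauer \cite{Ne} and for $I_\va$ by Sun and Wang
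\cite{SuW}.
\end{remark}

\subsection{Product Morrey Spaces}

For $0<r\le p<\infty$, the \emph{product Morrey space} $M^p_r$ is given by
$\|f\|_{M^p_r}:=\sup_R|R|^{1/p}\av f_{r,R}$, where $R$ runs over all
rectangles. Let $HM^p_r:=H_{M^p_r}$. The following is a multi-parameter
Hardy space version of the theorem of Adams \cite{Ad}.

\begin{theorem}
Let $0<r\le p<\infty$ and $\beta\in(1,\infty)$. Then $I_\va$ extends to a
bounded linear operator from $HM^p_r$ to $HM^{\beta p}_{\beta r}$ if and
only if $\frac{\alpha_i}{n_i}=\frac{\beta-1}{\beta p}$ for all $i$.
\end{theorem}

\begin{proof}
Fix $\theta\in(1-r/p,1)$. Summing over the dyadic dilates of $R$ in each
variable, we find that
$$\|f\|_{M^p_r}^r\sim\sup_R|R|^{r/p-1}\int_\rn|f|^r[\cM(\one_R)]^\theta.$$
The weight $[\cM(\one_R)]^\theta$ is a tensor product of $A_1$ weights with
constants independent of $R$. Also, $\cM$ is dominated by the composition of
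the $d$ partial maximal operators. Hence the weighted vector-valued maximal
inequality of Andersen and John \cite{AJ}, used in each variable, gives
Assumption \ref{ass} with $p_-:=r$. Finally,
$(M^p_r)^\beta=M^{\beta p}_{\beta r}$ and $\|\one_R\|_{M^p_r}=|R|^{1/p}$, so
\eqref{test} is the stated condition.
\end{proof}

\subsection{Mixed-Norm Lebesgue Spaces}

Let $d=n$ and $n_1=\cdots=n_d=1$. For $\vec p\in(0,\infty)^n$, the
quasi-norm of $L^{\vec p}$ is obtained by taking the $L^{p_i}$ quasi-norm in
$x_i$ successively for $i=1,\ldots,n$. Let $H^{\vec p}:=H_{L^{\vec p}}$.

\begin{theorem}
Let $\vec p\in(0,\infty)^n$ and $\beta\in(1,\infty)$. Then $I_\va$ extends
to a bounded linear operator from $H^{\vec p}$ to $H^{\beta\vec p}$ if and
only if $\alpha_i=\frac{\beta-1}{\beta p_i}$ for all $i$.
\end{theorem}

\begin{proof}
By Bagby's inequality \cite{Ba}, each partial maximal operator is bounded on
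$L^{\vec q}(\ell^u)$ when all the exponents lie in $(1,\infty)$. Thus
Assumption \ref{ass} holds with $p_-:=\min_ip_i$. Since
$\|\one_R\|_{L^{\vec p}}=\prod_i\ell(R_i)^{1/p_i}$, Theorem \ref{thm-H}
gives the result.
\end{proof}

\end{document}
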